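# The Pu inequality without reversibility, and the systole of quarter-pinched spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjectured sharp systolic inequality for all Finsler metrics on the projective plane, reversible or not. It implies Viterbo's inequality for convex bodies in ℂ² that are invariant under multiplication by $i$. We also prove the sharp inequality $\ell^2\le\pi\cdot\text{area}$ for ¼-pinched two-spheres, where the previous pinching constant was $0.83\ldots$. The common tool is a non-perturbative form of the fixed point theorem relating action to the Calabi invariant.

## 1. Results

A *Finsler metric* $F$ is a continuous field of norms, which need not satisfy $F(-v)=F(v)$. We call it *smooth* if it is smooth off the zero section and strongly convex. Let $K_q\subset T_q^*$ be the dual unit disc, and let $V(F)$ be the symplectic volume of $\bigcup_qK_q$. The Holmes–Thompson area is $V(F)/\pi$. The systole $\operatorname{sys}(F)$ is the least length of a non-contractible loop.

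**Theorem A.** *Every Finsler metric on $\mathbb{RP}^2$ satisfies*
$$\operatorname{area}_{HT}(F)\ge \tfrac2\pi\operatorname{sys}(F)^2 .$$
*For smooth $F$, equality holds if and only if every geodesic is a non-contractible closed curve of length $\operatorname{sys}(F)$.*

Pu [P] proved the inequality for Riemannian metrics, and Ivanov [I] for reversible Finsler metrics. Without reversibility, symmetrization and the Rogers–Shephard inequality give only the constant $4/(3\pi)$; compare [ABT, CT]. The sharp inequality was an open conjecture; see [CT, §1.2] and the references there.

**Corollary B.** *If a convex body $X\subset\mathbb C^2$ satisfies $iX=X$, then $c_{EHZ}(X)^2\le 2\operatorname{vol}(X)$. If $\partial X$ is smooth, equality holds if and only if $X$ is symplectomorphic to a ball.*

Here $c_{EHZ}$ is the least action of a closed characteristic on $\partial X$. Haim-Kislev and Ostrover [HO] disproved this inequality for general convex bodies and asked which symmetries restore it. Chaidez and Tanny [CT] proved it for bodies invariant under the quaternion group of order eight. For $i$-invariant bodies they proved it up to a factor less than $3/2$, and reduced the sharp statement to Theorem A.

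**Theorem C.** *Let $g$ be a smooth Riemannian metric on $S^2$ whose curvature satisfies $\min K\ge\frac14\max K>0$. The length $\ell$ of its shortest closed geodesic satisfies*
$$\ell^2\le\pi\operatorname{area}(g),$$
*with equality if and only if $g$ is Zoll.*

Abbondandolo, Bramham, Hryniewicz and Salomão [ABHS1] proved this for pinching greater than $(4+\sqrt7)/8\approx0.83$, confirming a conjecture of Babenko and Balacheff. I know of no later improvement. The problem of finding the range of validity is raised in [HS, §3]. Some pinching is needed, because of the Calabi–Croke sphere.

**Method.** We follow the strategy of Abbondandolo, Lange and Mazzucchelli [ALM], which builds on [ABHS1, ABHS2, BK]. On a surface of section, volume becomes the Calabi invariant and period becomes action. One then finds a fixed point whose action is at most half the normalized Calabi invariant. In [ALM, Theorem C] the return map must be $C^1$-close to the identity. We replace this by a one-sided bound.

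Let $\psi$ be a compactly supported diffeomorphism of $\mathbb R^2$ preserving $\omega=dx\wedge dy=d\lambda$. Its *action* $\sigma$ is the compactly supported function with $d\sigma=\psi^*\lambda-\lambda$, and $\operatorname{Cal}(\psi)=\int\sigma\,\omega$. Neither $\operatorname{Cal}(\psi)$ nor the action of a fixed point depends on $\lambda$.

Let $\Delta_\psi(z,v)$ be the counterclockwise angle from $v$ to $D\psi(z)v$, chosen continuously and equal to $0$ for large $z$. Consider the condition

> **(T)** For some $n\ge1$, $\Delta_{\psi^n}>-n\pi$ everywhere.

This condition is $C^1$-open. Angles add along orbits, so by compactness we can replace $n$ by a multiple to get $\Delta_{\psi^n}>-n\pi+C$ for any given $C$.

**Theorem D.** *If $\psi$ is compactly supported in an open round disc $B$ and satisfies (T), then it has a fixed point $p$ with*
$$\sigma(p)\le\frac{\operatorname{Cal}(\psi)}{2\operatorname{area}(B)}.$$

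Theorem D implies Theorem C. Both D and A follow from a discrete version of the fixed point inequality, Lemma 1. In it, crossings play the role of the Calabi invariant, as in Fathi's formula (see [GG]).

## 2. The discrete inequality

A *wiring diagram* consists of the graphs of $M$ continuous, piecewise smooth functions on a compact interval, called *wires*. We require general position: there are finitely many intersections, all transverse double points, with distinct interior abscissae. A point off the wires is in *gap $a$* if exactly $a$ wires pass above it.

A *cut* is one more such graph, in general position with the wires. Its *cost* is its number of crossings with the wires. It is *antiperiodic* if it starts in gap $a$ and ends in gap $M-a$, for some $a$.

**Lemma 1.** *Let $\kappa\ge0$. If every antiperiodic cut costs at least $M-2\kappa$, the diagram has at least $\binom M2-2M\kappa$ crossings.*

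The case $\kappa=0$ is a relative of Lins's theorem [L]; compare Cossarini's wall systems [Co]. The uncrossing below is the Demazure product of a word in adjacent transpositions.

*Proof.* Sweep from left to right. Whenever two wires are about to cross for the second time, let them touch and exchange continuations instead. The picture is unchanged, but it now consists of $M$ new wires, any two of which cross at most once.

Let $A_a$ be the set of the top $a$ new wires at the left end. Let $B_b(x)$ be the set of the top $b$ new wires at abscissa $x$.

We claim that some cut from gap $a$ at the left end to gap $b$ at $x$ costs at most $|A_a\triangle B_b(x)|$. Before the first crossing this number is $|a-b|$, and the claim is clear.

Now pass a crossing or touching between positions $j$ and $j+1$. Nothing changes for $b\ne j$. Just afterwards, the wire in position $j$ is one that started below the wire in position $j+1$. So either the former is not in $A_a$, or both are. Accordingly, $|A_a\triangle B_j|$ equals $|A_a\triangle B_{j-1}|+1$ or $|A_a\triangle B_{j+1}|+1$. Entering gap $j$ from that neighbouring gap proves the claim.

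At the right end, $|A_a\triangle B_{M-a}|=M-2|A_a\cap B_{M-a}|$. The hypothesis therefore gives
$$|A_a^c\cap B_{M-a}^c|=|A_a\cap B_{M-a}|\le\kappa\qquad\text{for all }a.$$
Let a new wire $y$ start in position $a(y)$ and end in position $b(y)$. The number of wires above it at both ends is
$$|A_{a(y)-1}\cap B_{b(y)-1}|\le\kappa+(a(y)+b(y)-M-1)_+ .$$
Moreover,
$$\sum_y(a(y)+b(y)-M-1)_+=\sum_{a=1}^{M-1}|A_a^c\cap B_{M-a}^c|\le M\kappa .$$
So at most $2M\kappa$ pairs keep their order. Every other pair crosses. ∎

## 3. Proofs of Theorem A and Corollary B

By approximation we may assume $F$ is smooth. Put $L=\operatorname{sys}(F)$ and $V=V(F)$. We must show $V\ge2L^2$.

A shortest non-contractible loop $\gamma$ is a closed geodesic. It is simple, since otherwise it splits into two shorter loops, one of them non-contractible. Cutting along $\gamma$ gives a closed disc $D$. Parametrize $\partial D=\mathbb R/2L\mathbb Z$ by arclength in the direction of $\gamma$.

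We will encode the boundary distances of $D$ in a wiring diagram of total weight $4L$. It stands in for a surface of section whose boundary covers $\gamma$ four times, as in [ALM, Theorem B]. No actual section is assumed to exist.

### Step 1. Weighted arcs

Let $\rho(p,q)$ be the least length of a path in $D$ from $p$ to $q$. On $\partial D$,
$$\rho(x,y)=y-x\qquad\text{if }0\le y-x\le L.\tag{1}$$
Indeed, a shorter path, continued along $\partial D$ to $x+L$, would give a non-contractible loop shorter than $L$.

For boundary points $p\le p'\le q\le q'\le p+2L$, any paths $q\to p$ and $q'\to p'$ meet. Exchanging their tails gives
$$\rho(q,p)+\rho(q',p')\ge\rho(q,p')+\rho(q',p).\tag{2}$$

Fix $m\ge2$, and put $\varepsilon=L/m$ and $x_j=j\varepsilon$. Constants in $O(\cdot)$ are independent of $m$. For $0\le j-i\le2m$ define
$$G(i,j)=\rho(x_j,x_i)+(j-i)\varepsilon .$$
Then $G(i,i)=0$, and by (1), $G(i,j)=2L$ when $j-i\ge m$. Set $G(i,j)=2L$ also for $j-i>2m$. For $i<j$ put
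$$w_{ij}=G(i,j)+G(i+1,j+1)-G(i,j+1)-G(i+1,j).$$
These numbers vanish for $j-i>m$, and they are non-negative by (2).

Regard $w_{ij}$ as the weight of an *arc* from $i+\frac12$ to $j+\frac12$, which *covers* the integers $i+1,\dots,j$. Telescoping shows that, for $i\le j$, the arcs covering both $i$ and $j$ have total weight
$$\sum_{i'<i,\ j'\ge j}w_{i'j'}=2L-G(i,j).$$
This has three consequences.

* Each integer is covered with weight $2L$.
* The arcs covering exactly one of $i,j$ have weight $2G(i,j)$.
* The arcs ending at $j+\frac12$ have weight $G(j,j+1)=O(\varepsilon)$, and so do the arcs starting there.

Next, take integers $t_0\le\dots\le t_r=t_0+m$ and shifts $c_k\in\{0,m\}$. We claim that
$$\sum_{k=0}^{r-1} G(t_k+c_k,\,t_{k+1}+c_k)\ge2L.\tag{3}$$
Indeed, shortest paths from $x_{t_{k+1}+c_k}$ to $x_{t_k+c_k}$ concatenate in $\mathbb{RP}^2$ to a loop homotopic to $\gamma^{-1}$. Their lengths add up to at least $L$, and the terms $(t_{k+1}-t_k)\varepsilon$ contribute another $L$.

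From now on, sums over arcs or pairs of arcs are taken modulo translation by $2m$. In particular $\sum w_{ij}=O(1)$. The weighted number of crossing pairs is
$$I=\sum_{i<i'<j<j'}w_{ij}w_{i'j'} .$$

### Step 2. $2V\ge I-4L^2-O(\varepsilon)$

We begin with Ivanov's argument [I], which does not use reversibility. The functions $f_j=\rho(x_j,\cdot)$, for $j\in\mathbb Z/2m$, are Lipschitz. Let $q$ be an interior point where all of them are differentiable. Then $df_j(q)\in\partial K_q$ is the Legendre transform of the final unit velocity of any shortest path from $x_j$ to $q$.

Choose these paths successively. Each new path follows an earlier one from the first point where it meets their union. The paths remain shortest and form a tree rooted at $q$. Distinct branches at $q$ arrive with distinct velocities.

By planarity, the points $x_j$ in one branch form a cyclic interval, and these intervals have the same cyclic order as the branches. Thus the covectors $df_j(q)$ are the consecutive vertices, possibly repeated, of a convex polygon inscribed in $K_q$. Its signed area is $\frac12\sum_j df_j\wedge df_{j+1}$. Integrating and applying Stokes' theorem gives
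$$2V\ge\sum_j\int_{\partial D}f_j\,dg_j,\qquad g_j=f_{j+1}-f_j .$$

We have $|g_j|=O(\varepsilon)$. By (2), $g_j$ is monotone on the boundary outside $[x_j,x_{j+1}]$, and on that interval it is uniformly Lipschitz. So its total variation on $\partial D$ is $O(\varepsilon)$. Replacing each integral by its Riemann–Stieltjes sum at the points $x_i$ therefore costs $O(\varepsilon^2)$.

Now $g_j(x_{i+1})-g_j(x_i)=w_{ij}$ for $j-2m<i<j$, and $f_j(x_j)=0$. Hence
$$2V\ge\sum w_{ij}\,\rho(x_j,x_i)-O(\varepsilon)=\sum w_{ij}G(i,j)-\varepsilon\sum (j-i)w_{ij}-O(\varepsilon).$$

Counting covered integers gives $\varepsilon\sum(j-i)w_{ij}=\varepsilon\cdot2m\cdot2L=4L^2$.

Finally, $2G(i,j)$ is the weight of the arcs crossing the arc $(i,j)$, up to arcs sharing an endpoint with it. The latter have weight $O(\varepsilon)$. So $\sum w_{ij}G(i,j)=I+O(\varepsilon)$, which completes Step 2.

### Step 3. $I\ge8L^2-O(\varepsilon)$

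Keep $m$ fixed. Consider the non-negative $2m$-periodic weights, supported on $j-i\le m$, that cover all integers equally. They form a rational polyhedral cone. So, along a sequence $N\to\infty$, there are integer weights $W$ in this cone with $W/N\to w$. Each integer is covered $P=(2L+o(1))N$ times.

**The diagram.** In the upper half-plane, draw $W_{ij}$ copies of the parabolic arc $y=(x-i-\frac12)(j+\frac12-x)$. Perturb their endpoints slightly and periodically to get general position. Any two of these arcs cross at most once. In the lower half-plane, draw their images under the glide reflection $(x,y)\mapsto(x+m,-y)$.

Around each half-integer on the axis place a small rectangle. Choose it, and the much smaller perturbation, so that the arcs ending there enter through its left side, those starting there leave through its right side, and no other arc meets it. Both sides meet the same number $k=(O(\varepsilon)+o(1))N$ of arcs.

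Replace the contents of the rectangle by $k$ strands that cross pairwise once. Do this equivariantly under the glide reflection. Over $[0,m]$ we obtain a wiring diagram with $M=2P$ wires.

The rectangles, and the pairs of arcs with a common endpoint, contribute $(O(\varepsilon)+o(1))N^2$ crossings. So the number of crossings is at most
$$(I+O(\varepsilon)+o(1))N^2.\tag{4}$$

**The cost of a cut.** An antiperiodic cut extends, at no extra cost per period, to a glide-invariant curve. We can push this curve out of the rectangles without increasing its cost. Indeed, the strands in a rectangle join opposite points among $2k$ cyclically ordered endpoints. A path through the rectangle that cuts off $r\le k$ endpoints therefore crosses at least $r$ strands, while going around costs $r$.

The glide reflection exchanges the half-planes, so the curve meets the axis. One period of it splits into paths in the upper or lower half-plane. These join points of the axis that lie between rectangles. Label those points by the nearest integers $t_0,\dots,t_r=t_0+m$.

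The $k$-th path crosses every arc in its half-plane that covers exactly one of $t_k,t_{k+1}$. The number of such arcs is
$$2\bigl(P-\#\{\text{arcs covering both}\}\bigr).$$
This number does not increase when the interval between $t_k$ and $t_{k+1}$ shrinks.

Replace $t_k$ by $\min(t_0+m,\ \max_{l\le k}t_l)$. The new sequence is monotone. It has at most $m$ non-trivial steps, each contained in the corresponding old step. By (3), the cut costs at least $(4L-o(1))N=M-o(N)$, uniformly over all antiperiodic cuts.

Lemma 1 now gives at least $(8L^2-o(1))N^2$ crossings. Comparing with (4) proves Step 3.

Steps 2 and 3 give $2V\ge4L^2-O(\varepsilon)$. Letting $m\to\infty$ proves the inequality.

### The equality case

Suppose $F$ is smooth and $V=2L^2$. The unit covectors along shortest non-contractible geodesics form a closed set $S$. Suppose $S$ is not the whole unit cotangent bundle. Shrink $\bigcup K_q$ by a $C^\infty$-small deformation supported away from $S$.

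By compactness, the shortest non-contractible geodesics of the new metric have cotangent lifts close to $S$. They are therefore geodesics of $F$ with the same length. The systole is unchanged and $V$ has decreased, contradicting the inequality.

Conversely, suppose all geodesics are non-contractible closed curves of length $L$. The geodesic flow is then a free circle action on the lens space $L(4,1)$, with Euler number of absolute value $4$. The contact volume $2V$ equals $4L^2$ by [ALM, §1.1]. ∎

### Proof of Corollary B

We recall the reduction of [CT]. Identify $\mathbb C^2$ with the quaternions, with $i$ acting on the right. The map
$$z\mapsto(q,p)=\bigl(zjz^{-1},\ \tfrac14zk\bar z\bigr)$$
is a double cover of the complement of the zero section in $T^*S^2$. It pulls $p\,dq$ back to the standard form $\frac12\langle zi,dz\rangle$. It turns multiplication by $i$ into $(q,p)\mapsto(-q,-p)$, the lift of the antipodal map.

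The preimage of a cotangent fibre is a real 2-plane, on which the map is complex squaring in suitable linear coordinates. Since $X=-X$, the slice of $X$ by this plane is an intersection of symmetric strips. Squaring maps each strip onto a convex region bounded by a parabola.

Thus a smooth $X$ defines a smooth Finsler metric on $\mathbb{RP}^2$, and $\operatorname{vol}(X)=4V$. A closed geodesic of length $L$, traversed four times, lifts to a closed characteristic of action $4L$. Hence
$$c_{EHZ}(X)^2\le16L^2\le8V=2\operatorname{vol}(X).$$
The non-smooth case follows by approximation.

If $\partial X$ is smooth and equality holds, Theorem A shows that all characteristics are closed with minimal period $c_{EHZ}(X)$. A star-shaped domain in $\mathbb C^2$ with this property is symplectomorphic to a ball [ABHS2, Proposition 4.3]. The converse is clear. ∎

## 4. Proof of Theorem D

Let $-\kappa\le0$ be the least action of a fixed point. We show that $\operatorname{Cal}(\psi)\ge-2\kappa\operatorname{area}(B)$.

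### Step 1. A direction field

For a continuous function $\theta:\mathbb R^2\to\mathbb R$, define its pull-back $T\theta$ by
$$T\theta(z)+\Delta_\psi(z,e^{iT\theta(z)})=\theta(\psi z).$$
The operator $T$ preserves order, and commutes with maxima and with adding $\pi$. Condition (T) gives $T^n0<n\pi$. By compactness, $T'=T-\pi+\eta$ satisfies $T'^n0\le0$ for small $\eta>0$.

The function $\theta=\max_{0\le k<n}T'^k0$ is compactly supported in $B$ and satisfies $T'\theta\le\theta$. After smoothing it, we still have $T\theta-\pi<\theta$.

Interpolate linearly from $\theta_0=\theta$ to $\theta_N=T\theta-\pi$. Take $N$ large enough that $0<\theta_j-\theta_{j+1}<\pi$ everywhere.

### Step 2. Foliations

The vector field $e^{i\theta_j}$ has no zeros and equals $e_j=e^{-i\pi j/N}$ outside $B$. By Poincaré–Bendixson, each trajectory leaves $B$ in both directions and then continues as a straight ray.

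For $j<N$, let $u_j$ be the function that is constant on trajectories and equals $\det(e_j,\cdot)$ on their incoming rays. Put $u_N=-u_0\circ\psi$.

For every $j\le N$, the function $u_j$ is a submersion whose level sets, called *leaves*, are the trajectories of $e^{i\theta_j}$. It increases to their left, and $u_j-\det(e_j,\cdot)$ is bounded. Each map $(u_j,u_{j+1})$ is thus a proper local diffeomorphism of $\mathbb R^2$, hence a diffeomorphism.

Outside a compact set, $u_j$ is locally either $\det(e_j,\cdot)$ or its composition with a fixed compactly supported diffeomorphism of $\mathbb R$. So the maps $(u_j,u_{j+1})$ and their inverses have bounded derivatives of all positive orders.

### Step 3. A generating function

Let $\mu=g\omega$, where $g$ is a positive Schwartz function equal to $1$ on $B$. This measure is $\psi$-invariant, and its mass $m$ can be taken arbitrarily close to $\operatorname{area}(B)$. Put
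$$E_j(s)=\{u_j>s\},\qquad h_j(s,s')=\tfrac12\,\mu\bigl(E_j(s)\triangle E_{j+1}(s')\bigr).$$
The $h_j$ are smooth, since $\mu$ has a Schwartz density in the coordinates $(u_j,u_{j+1})$.

Give each leaf of $u_j$ the measure $\mu/|du_j|$. Let $y_j(z)$ be half the difference between the mass ahead of $z$ and the mass behind $z$ on its leaf. This function is strictly decreasing along leaves, and $y_N=-y_0\circ\psi$.

The function $u_{j+1}$ increases along the leaves of $u_j$, while $u_j$ decreases along those of $u_{j+1}$. So, at the point $p$ with $(u_j,u_{j+1})(p)=(s,s')$,
$$\partial_sh_j=y_j(p),\qquad\partial_{s'}h_j=-y_{j+1}(p).\tag{5}$$

Define
$$S(z)=\sum_{j=0}^{N-1}h_j(u_j(z),u_{j+1}(z))-\frac m2 .$$
The form $\nu=-y_0\,du_0$ is a primitive of $g\omega$, and (5) gives $dS=\psi^*\nu-\nu$. In particular, $S$ is constant outside $B$.

As $z\to\infty$ in a generic direction, all $|u_j(z)|$ tend to infinity and the sequence $u_0(z),\dots,u_N(z)$ changes sign exactly once. So this constant is $0$. Thus $S$ is the action of $\psi$ for the primitive $\nu|_B$. Consequently $S\ge-\kappa$ at fixed points, and $\int S\,d\mu=\operatorname{Cal}(\psi)$.

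We claim that
$$\sum_{j=0}^{N-1}h_j(s_j,s_{j+1})\ge\frac m2-\kappa\qquad\text{whenever }s_N=-s_0.\tag{6}$$
Minimize the left side over $(s_0,\dots,s_{N-1})\in[-\infty,\infty]^N$. Note that $\mu(E_0(s_0))+\mu(E_N(-s_0))=m$.

If some $s_j$ is infinite, then $E_j(s_j)$ is empty or the whole plane. The triangle inequality for symmetric differences then bounds the sum below by $m/2$.

Otherwise the minimum is a critical point. Let $p_j$ be the point with $(u_j,u_{j+1})(p_j)=(s_j,s_{j+1})$. For $0<j<N$, equation (5) gives $y_j(p_{j-1})=y_j(p_j)$. These two points lie on one leaf, so all $p_j$ equal a single point $p$.

The equation for $s_0$ reads $y_0(p)=y_0(\psi p)$. Also $u_0(\psi p)=-s_N=u_0(p)$. Hence $\psi p=p$, and the minimum equals $m/2+S(p)$. This proves (6).

### Step 4. Sampling

Choose $M$ independent points with law $\mu/m$. For each such point $z$, draw the piecewise linear wire through $(j,u_j(z))$, $0\le j\le N$. The following statements hold almost surely as $M\to\infty$.

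A cut with heights $s_j$ at the integers crosses, over $[j,j+1]$, the wire of every sample point in $E_j(s_j)\triangle E_{j+1}(s_{j+1})$. By the bivariate Glivenko–Cantelli theorem, the empirical measures of these sets converge uniformly in the heights.

If the cut is antiperiodic, then $\mu(E_0(s_0))+\mu(E_N(s_N))=m+o(1)$. Replacing $s_N$ by $-s_0$ therefore changes $E_N$ by measure $o(1)$. By (6), every antiperiodic cut costs at least $M(1-2\kappa/m-o(1))$.

By the law of large numbers for pairs, the number of crossings divided by $M^2$ tends to
$$\frac1{2m^2}\int(2S+m)\,d\mu=\frac12+\frac{\operatorname{Cal}(\psi)}{m^2}.$$
Lemma 1 bounds this below by $\frac12-2\kappa/m$. Hence $\operatorname{Cal}(\psi)\ge-2\kappa m$. Letting $m\to\operatorname{area}(B)$ finishes the proof. ∎

## 5. Passing to the annulus

On the strip $\mathbb R\times[0,\pi]$ put $\lambda=\cos\theta\,dx$ and $\omega=d\lambda=\sin\theta\,dx\wedge d\theta$. Let $A$ be the quotient by $x\mapsto x+L$.

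**Proposition 2.** *Let $\Phi=(X,\Theta)$ be a diffeomorphism of the strip that commutes with this translation and preserves each boundary line. Let $\sigma\in C^\infty(A)$ satisfy*
$$\Phi^*\lambda-\lambda=d\sigma,\qquad\sigma=(X-x)\cos\theta\ \text{ on }\partial A.$$
*Assume (T), where $\Delta$ is measured in the coordinates $(x,\theta)$ and vanishes on vectors tangent to the boundary. If $\int_A\sigma\omega<0$, then $\Phi$ has an interior fixed point with $\sigma<0$.*

*Proof.* **Cutting off.** We modify $\Phi$ near $\theta=0$; the other boundary is treated in the same way. With $r=2\sin(\theta/2)$ we have $\omega=r\,dx\wedge dr$ and $\lambda=dx+\lambda'$, where $\lambda'=-\frac12r^2dx$.

Write $\Phi(x,r)=(X(x,r),\,r\,b(x,r))$. The maps $(X(x,tr),\,r\,b(x,tr))$ preserve $\omega$. At $t=0$ this map is $(f(x),r/\sqrt{f'(x)})$, where $f=X(\cdot,0)$. Join $f$ linearly to the identity. This gives an area-preserving isotopy from the identity to $\Phi$ near the boundary. Its vector field is tangent to the boundary, so it has a Hamiltonian $r^2h_t(x,r)$ with $h$ smooth.

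Let $\chi$ be a smooth function equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Put $u=\log r$ and $k_t=\chi(\varepsilon u)h_t$. The vector field $Z_t$ defined by $\iota_{Z_t}\omega=d(r^2k_t)$ is
$$\dot x=2k+\partial_uk,\qquad\dot u=-\partial_xk .$$
It is $C^1$-bounded in $(x,u)$, uniformly in $\varepsilon$, and its $u$-derivative is $O(\varepsilon+r)$.

Its time-one map is the identity near the boundary. Within the collar it equals $\Phi$ for $u\ge-1/\varepsilon+C$, where $C$ is independent of $\varepsilon$. So it patches with $\Phi$ to give a diffeomorphism $\Phi_\varepsilon$.

*Actions.* The action of this flow for $\lambda'$ is the integral of $\lambda'(Z_t)+r^2k_t$ along trajectories. It is $O(r^2)$ and vanishes near the boundary. Where the cutoff is inactive it equals $\sigma-(X-x)$, by the boundary condition on $\sigma$.

So $\Phi_\varepsilon$ has an action $\sigma_\varepsilon$ for $\lambda$ that vanishes near $\partial A$ and equals $\sigma$ outside the shrinking collars. In the collar at $\theta=0$ it equals $X_\varepsilon-x+O(r^2)$. Consequently $\int\sigma_\varepsilon\omega\to\int\sigma\omega$, and fixed points in the modified collars have action $o(1)$.

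*Condition (T).* Fix $n\ge2$ as in (T). On a small fixed collar $0<r\le r_1$, and for small $\varepsilon$, both $D\Phi^n$ and $D\Phi_\varepsilon^n$ send $\partial_u$ close to $\partial_u$. Hence $|\Delta_{\Phi_\varepsilon^n}(z,\partial_\theta)|<\pi/2$ there, and likewise for $\Phi^n$.

The angles of two vectors at one point differ by less than $\pi$. So $\Delta_{\Phi_\varepsilon^n}>-3\pi/2>-n\pi$ on this collar. Outside the fixed collars, $\Phi_\varepsilon^n=\Phi^n$ for small $\varepsilon$, and their angles agree. Thus $\Phi_\varepsilon$ satisfies (T).

**Embedding in a disc.** Fix a small $\varepsilon$. Identify the interior of the $N$-fold cover of $A$ with a punctured disc of area $2NL$ by
$$\arg z=\frac{2\pi x}{NL},\qquad\pi|z|^2=NL(1+\cos\theta).$$
Then $\Phi_\varepsilon$ becomes a compactly supported area-preserving map $\psi$ of the disc. The standard primitive pulls back to $\lambda+dx$, so $\psi$ has action $\sigma_\varepsilon+X_\varepsilon-x$. By Stokes' theorem,
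$$\int_A(X_\varepsilon-x)\,\omega=-\int_A dX_\varepsilon\wedge\lambda=\int_A dX_\varepsilon\wedge d\sigma_\varepsilon=0 .$$
Hence $\operatorname{Cal}(\psi)=N\int_A\sigma_\varepsilon\omega$.

In the disc, the frame $(\partial_x,\partial_\theta)$ is orthogonal and turns with $\arg z$. So, for fixed $n$, the angles $\Delta_{\psi^n}$ and $\Delta_{\Phi_\varepsilon^n}$ differ by at most $\pi+O(1/N)$. Choose $n$ with $\Delta_{\Phi_\varepsilon^n}>-n\pi+2\pi$. Then choose $N$ so large that $\psi$ satisfies (T) and $|X_\varepsilon-x|<NL$.

Theorem D now gives a fixed point of $\Phi_\varepsilon$ with $\sigma_\varepsilon\le\frac1{4L}\int_A\sigma_\varepsilon\omega$. This bound is negative and stays away from $0$ as $\varepsilon\to0$. So the point lies outside the modified collars, and it is the required fixed point of $\Phi$. ∎

## 6. Proof of Theorem C

**Lemma 3.** *Let $D$ be a Riemannian disc with geodesic boundary and $0<K\le1$. Every geodesic chord of $D$ has length at least $\pi$. If the length is $\pi$, then $K=1$ somewhere on the chord.*

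*Proof.* Let $d$ be the distance to $\partial D$. Along an inward normal geodesic, solve $y''+Ky=0$ with $y(0)=1$ and $y'(0)=0$. Before the first focal point, the Hessian of the corresponding distance function in the perpendicular direction is $y'/y<0$.

By Sturm comparison, $y'/y\ge-\tan t$ for $0<t<\pi/2$, with equality only if $K=1$ on $[0,t]$. Likewise, $y(\pi/2)=0$ only if $K=1$ on $[0,\pi/2]$.

Let $R$ be the distance from $\partial D$ to its cut locus. We claim that a point $q$ with $d(q)=R$ cannot be reached by two minimizing normal geodesics that are both non-focal at $q$.

Two such geodesics would define smooth distance functions $d_1,d_2$ near $q$ with distinct gradients. On the curve $\{d_1=d_2\}$ we have $d_1\ge R$, since the normal exponential map is injective below $R$. So $q$ minimizes $d_1$ on this curve, which forces $\nabla d_1(q)=-\nabla d_2(q)$. The second derivative of $d_1+d_2$ along the curve is then $y_1'/y_1+y_2'/y_2<0$, a contradiction.

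Thus a nearest cut point is focal, and $R\ge\pi/2$.

Now let $c$ be a chord of length $l\le\pi$. If $d$ reaches $\pi/2$ on $c$, then $l=\pi$ and both halves of $c$ are minimizing normal geodesics. Hence $R=\pi/2$. By the claim one half is focal, so $K=1$ on it.

Otherwise $v=\sin(d\circ c)$ is smooth, positive inside, zero at the ends, and satisfies
$$v''+v=\cos d\,\bigl(y'/y+\tan d\bigr)\bigl(1-(d\circ c)'^2\bigr)\ge0 .$$
Integrating against $\sin(\pi t/l)$ gives $l=\pi$ and $v''+v\equiv0$. At the maximum of $d\circ c$ we get $y'/y=-\tan d$, so $K=1$ there. ∎

Normalize the metric so that $\frac14\le K\le1$. Let $\gamma$ be a shortest closed geodesic, of length $L$. On a non-negatively curved sphere every shortest closed geodesic is simple [CC]. So $\gamma$ bounds two discs $D_\pm$.

### The return map

Shoot a geodesic into $D_\pm$ from $\gamma(x)$, at angle $\theta\in(0,\pi)$ with $\gamma'$. We use the following facts about positively curved spheres; see [ABHS1, §3].

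* The geodesic returns to $\gamma$ after a time $\tau_\pm(x,\theta)$ (Birkhoff). Its position and unsigned angle on return define a diffeomorphism $\Phi_\pm$ of the open annulus, and $\Phi_\pm^*\lambda-\lambda=d\tau_\pm$.
* The functions $\tau_\pm$ extend smoothly to $A$, and the maps $\Phi_\pm$ extend to diffeomorphisms of $A$. On $\partial A$ they give the first conjugate time and point along $\gamma$, forwards or backwards.
* The full return time $\tau=\tau_++\tau_-\circ\Phi_+$ satisfies $\int_A\tau\omega=2\pi\operatorname{area}(g)$.

Lift $\Phi_\pm$ to the strip so that $\Phi_\pm(x,0)=(x+\tau_\pm,0)$. Then $\Phi_\pm(x,\pi)=(x-\tau_\pm+kL,\pi)$, where $k$ is the degree with which the chords from $\gamma(x)$ sweep out $D_\pm$.

To compute $k$, let $J$ be the Jacobi field along a chord with $J(0)=0$ and $J'(0)=1$. Since $\gamma$ is a geodesic, $J'(\tau_\pm)=-\partial_\theta\Theta_\pm$, where $\Theta_\pm$ is the return angle. Gauss–Bonnet gives
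$$2\pi k=\int_0^\pi\!\!\int_0^{\tau_\pm}KJ\,dt\,d\theta=\int_0^\pi(1+\partial_\theta\Theta_\pm)\,d\theta=2\pi .$$
So $k=1$. Therefore $\Phi=\Phi_-\circ\Phi_+-(L,0)$ and $\sigma=\tau-L$ satisfy the two identities in Proposition 2, and
$$\int_A\sigma\omega=2\pi\operatorname{area}(g)-2L^2.\tag{7}$$

### Condition (T)

At an interior point, a vector $(\delta x,\delta\theta)$ corresponds to the normal Jacobi field with $(J,J')=(-\sin\theta\,\delta x,\ \delta\theta)$. The map $D\Phi$ evolves this field for time $\tau$. The argument $\varphi$ of $(-J/2,J')$ satisfies
$$\varphi'=2K\cos^2\varphi+\tfrac12\sin^2\varphi\ge\tfrac12 .$$

By Lemma 3, $\tau\ge2\pi$, and if $\tau=2\pi$ then $K=1$ somewhere along the geodesic. On $\partial A$ the same holds by Sturm comparison. Hence the increment $P$ of $\varphi$ during one return is strictly greater than $\pi$. It depends continuously on the point of $A$ and on $\varphi(0)$. So $P\ge\pi+\eta$ for some $\eta>0$.

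The vectors $(\delta x,\delta\theta)$ and $(-J/2,J')$ differ by a positive diagonal matrix. Their arguments thus differ by a continuous error $e$ with $|e|<\pi/2$. By connectedness,
$$\Delta_\Phi=P-2\pi j+e_{\rm end}-e_{\rm start}$$
for a constant integer $j$.

Take the vector $\partial_\theta$ and let the base point tend to $\partial A$. Then $P\to2\pi$, while $\Delta_\Phi$ tends to a value in $(-\pi/2,\pi/2)$. Hence $j=1$.

Along an orbit the errors telescope, so
$$\Delta_{\Phi^n}\ge-n\pi+n\eta-\pi .$$
This proves (T) for large $n$.

### Conclusion

Suppose $L^2>\pi\operatorname{area}(g)$. Then (7) and Proposition 2 give a fixed point with $\tau<L$. This is a closed geodesic shorter than $\gamma$, a contradiction.

Now suppose $L^2=\pi\operatorname{area}(g)$ and $\Phi\ne\mathrm{id}$. Choose a small disc $U$ in the open strip with $\Phi(U)\cap U=\varnothing$. Precompose $\Phi$ with the time-one map of a $C^\infty$-small, non-zero, $L$-periodic Hamiltonian $H\le0$ supported in the translates of $U$.

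The fixed points and their actions are unchanged, and (T) persists. The integral of the action becomes $2\int_A H\omega<0$. Proposition 2 again gives a closed geodesic shorter than $\gamma$.

Hence $\Phi=\mathrm{id}$ and $\tau\equiv L$, so $g$ is Zoll. Conversely, a Zoll two-sphere whose geodesics have length $L$ has area $L^2/\pi$ [W]. ∎

## References

[ABHS1] A. Abbondandolo, B. Bramham, U. Hryniewicz, P. Salomão, *A systolic inequality for geodesic flows on the two-sphere*, Math. Ann. 367 (2017).

[ABHS2] A. Abbondandolo, B. Bramham, U. Hryniewicz, P. Salomão, *Sharp systolic inequalities for Reeb flows on the three-sphere*, Invent. Math. 211 (2018).

[ALM] A. Abbondandolo, C. Lange, M. Mazzucchelli, *Higher systolic inequalities for 3-dimensional contact manifolds*, arXiv:2107.12138.

[ABT] J. C. Álvarez Paiva, F. Balacheff, K. Tzanev, *Isosystolic inequalities for optical hypersurfaces*, Adv. Math. 301 (2016).

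[BK] G. Benedetti, J. Kang, *A local contact systolic inequality in dimension three*, J. Eur. Math. Soc. 23 (2021).

[CC] E. Calabi, J. Cao, *Simple closed geodesics on convex surfaces*, J. Differential Geom. 36 (1992).

[CT] J. Chaidez, S. Tanny, *The Pu inequality and the Viterbo conjecture with finite symmetry*, arXiv:2610.31906.

[Co] M. Cossarini, *Discrete surfaces with length and area and minimal fillings of the circle*, PhD thesis, IMPA (2018).

[GG] J.-M. Gambaudo, É. Ghys, *Enlacements asymptotiques*, Topology 36 (1997).

[HO] P. Haim-Kislev, Y. Ostrover, *A counterexample to Viterbo's conjecture*, arXiv:2405.16513.

[HS] U. Hryniewicz, P. Salomão, *Global surfaces of section for Reeb flows in dimension three and beyond*, arXiv:1712.01925.

[I] S. Ivanov, *Filling minimality of Finslerian 2-discs*, Proc. Steklov Inst. Math. 273 (2011).

[L] S. Lins, *A minimax theorem on circuits in projective graphs*, J. Combin. Theory Ser. B 30 (1981).

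[P] P. M. Pu, *Some inequalities in certain nonorientable Riemannian manifolds*, Pacific J. Math. 2 (1952).

[W] A. Weinstein, *On the volume of manifolds all of whose geodesics are closed*, J. Differential Geom. 9 (1974).
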